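\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corA}{Corollary A$'$}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corB}{Corollary B$'$}
\newcommand\F{\mathbb F}
\newcommand\Z{\mathbb Z}
\newcommand\gen[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Presentations of finite simple groups of large rank]
{Presentations of finite simple groups of large rank:\\ four relations suffice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every finite simple group of sufficiently large rank, over any finite field, has a presentation with $2$ generators and at most $4$ relations. The number $4$ is best possible. The universal cover of such a group has a presentation with $2$ generators and $3$ relations, and a profinite presentation with $2$ generators and $2$ relations. Thus, in large rank, Wilson's conjecture is true for profinite presentations, and is true to within one relation for ordinary ones. We deduce that several families of classical groups are efficient, and obtain the sharp bound $\dim H^2(G,M)\le 2\dim M$ for all modules $M$ of simple groups $G$ of large rank.
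\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the least number of relations that will define a finite simple group.

The classical lower bound is Schur's: if $\gen{X\mid R}$ is a presentation of a finite group $G$, then $|R|-|X|$ is at least the number $d(M(G))$ of generators of the Schur multiplier. A group attaining this bound is called \emph{efficient}. For a simple group we have $d(M(G))\le2$, so the bound asks for $2$, $3$ or $4$ relations. Wilson \cite{Wi} conjectured that the universal cover of every finite simple group has a presentation with $2$ generators and $2$ relations; this would make all of these groups efficient.

In the other direction, Guralnick, Kantor, Kassabov and Lubotzky \cite{GKKL1} showed that a bounded number of relations is enough for all nonabelian finite simple groups other than $^2G_2(q)$. Their bound was $1000$. They later lowered it to $49$, and to $25$ for $\SL(n,q)$, and suggested that the true value may be $4$ \cite{GKKL3}. We prove this in large rank. As in \cite{GKKL1}, the rank of $A_n$ is taken to be $n-1$.

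\begin{thmA}
There is a constant $n_0$ such that the following hold for every finite simple group $G$ of rank at least $n_0$.
\begin{itemize}
\item[\rm(a)] $G$ has a presentation with $2$ generators and at most $4$ relations.
\item[\rm(b)] The universal cover of $G$ has a presentation with $2$ generators and $3$ relations.
\item[\rm(c)] Write $G=H/Z(H)$, where $H$ is $A_n$, $\SL(n,q)$, $\SU(n,q)$, $\Sp(n,q)$ or $\Omega^\epsilon(n,q)$. If $Z\le Z(H)$ has odd order, then $H/Z$ has a presentation with $2$ generators and $3$ relations.
\end{itemize}
\end{thmA}

There is no condition on $q$. Part (a) cannot be improved, since ${\rm P}\Omega^+(4m,q)$ has multiplier $C_2\times C_2$ when $q$ is odd. Comparison with Schur's bound gives the exact number of relations for several families:

\begin{corA}
For all sufficiently large $n$ the following groups have efficient presentations on $2$ generators: $\PSL(n,q)$ when $(n,q-1)$ is odd and greater than $1$; $\PSU(n,q)$ when $(n,q+1)$ is odd and greater than $1$; $\Omega^\epsilon(n,q)$ when $q$ is odd; ${\rm P}\Omega^+(n,q)$ when $q$ is odd and $4\mid n$; and $A_n$.
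\end{corA}

Theorem~A(b) falls one relation short of Wilson's conjecture, and we have not been able to remove that relation. It can be removed in the category of profinite groups:

\begin{thmB}[The profinite Wilson conjecture in large rank]
The universal cover of every finite simple group of rank at least $n_0$ has a profinite presentation with $2$ generators and $2$ relations. Consequently, every finite quasisimple group $G$ of rank at least $n_0$ has a profinite presentation with $2$ generators and $2+d(M(G))$ relations, and none with fewer relations.
\end{thmB}

\begin{corB}
If $G$ is a finite quasisimple group of rank at least $n_0$, and $\ell$ is a prime, then $\dim H^2(G,M)\le2\dim M$ for every finite $\F_\ell G$-module $M$.
\end{corB}

In \cite{GKKL2} the bounds of $18$ profinite relations and $17.5\dim M$ were proved for all finite quasisimple groups, and the values $4$ and $2\dim M$ were predicted. The trivial module for ${\rm P}\Omega^+(4m,q)$ shows that Corollary~B$'$ is sharp.

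\subsection{Outline of the proofs}
Our presentations all have the form
\begin{equation}\label{shape}
\big\langle y,w\ \big|\ (y^k)^{w^3}=y^{k+1},\ \ y^{p^2}=\big(w^j(w^j)^{y^k}\big)^2,\ \ (w^3v)^c=P\big\rangle
\end{equation}
for suitable integers $p,j,k,c$ and words $v,P$.

In Section~\ref{two} we study the first two relations. They lead to a group $\Gamma$ having $p^2$ conjugate elements of order $3$, arranged in $p$ \emph{columns}, such that elements taken from different columns generate an alternating group. It follows that the subgroup generated by a few columns has many pairwise commuting conjugates. In Section~\ref{action} we map $\Gamma$ onto any alternating or classical group of large rank. In Section~\ref{local} we show that a bounded number of relators, all lying in four columns, are enough to cut the subgroup generated by all of the columns down to a central extension of the target. This is where the main theorem of \cite{GKKL1} is used.

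The size of that bounded number does not matter: we put each relator into a separate one of the commuting conjugates, and let $P$ be the product. In Section~\ref{proofA} we see that the single relation $(w^3v)^c=P$ does the work of all of them. For Theorem~B we show in Section~\ref{proofB} that, in the relation module, these relators fit into room left unused by the first two relations.

\subsection{Historical remarks}
Campbell and Robertson \cite{CR} proved Wilson's conjecture for $\SL(2,p)$, $p$ prime, long before it was stated. Their presentation amalgamates two power relations into one, as the second relation in \eqref{shape} does. Efficient presentations of many individual simple groups have been found by computer; see \cite{CHRR}. The profinite conjecture was proved for $\SL(2,q)$, and for the double covers of infinitely many alternating groups, in \cite{GKKL4}.

The closest precursor of \eqref{shape} is in \cite[Sec.~3.1]{GKKL3}. There, for primes $p\equiv11\pmod{12}$, Neumann's presentation \cite{Ne} of the subgroup $T$ of index $2$ in $\AGL(1,p)$ is combined with Carmichael's presentation \eqref{Carm} to give $3$ relations for $A_{p+2}\times T$; a fourth relation, a power of exponent prime to $|T|$, then kills $T$. We have borrowed this scheme, including the use of two powers of one generator. Our additions are the reduction of those three relations to two, the passage from $p$ to $p^2$ (which turns a finite group into one mapping onto all of our targets), and the use of the last relation to carry arbitrarily many others.

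\section{Elementary preliminaries}

\subsection{Presentations}
Groups act on the right, and $g^h=h^{-1}gh$. We will need Carmichael's presentation \cite{Ca}
\begin{equation}\label{Carm}
A_{m+2}=\gen{x_1,\dots,x_m\mid x_t^3=(x_tx_u)^2=1\text{ for }t\ne u},
\end{equation}
in which $x_t$ is the $3$-cycle $(\alpha,\alpha',t)$ for two additional points $\alpha,\alpha'$.

The following standard facts will be used without comment. If $K$ is perfect then $Z(K/Z(K))=1$. If $\tilde G\to G$ is a central extension, then a homomorphism from a perfect group to $G$ has at most one lift to $\tilde G$. Moreover, each perfect subgroup $H\le G$ is the image of exactly one perfect subgroup of $\tilde G$, namely the derived group of any subgroup mapping onto $H$.

\subsection{Spaces}
In order to treat all types at once, by a \emph{space} we mean a finite set, a vector space over a finite field, or such a vector space equipped with a nondegenerate hermitian, symplectic or quadratic form (of even dimension, for a quadratic form in characteristic $2$). The dimension of a set is its size, and an \emph{isometry} is a bijection preserving the structure. The symbol $\perp$ denotes disjoint union, direct sum or orthogonal sum. In the linear case a summand is always accompanied by a specified complement, and an isometry is said to carry one summand to another only if it also carries the one complement to the other.

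Let $G(V)$ be $\Alt(V)$, $\SL(V)$, $\SU(V)$, $\Sp(V)$ or $\Omega(V)$, as appropriate. If $V=U\perp U'$ then $G(U)$ is identified with the group of elements of $G(V)$ that preserve $U$ and are trivial on $U'$. An isometry of odd order lies in $G(V)$, provided that it has determinant $1$ in the linear and unitary cases.

Assume that $\dim V\ge20$. Then $G(V)$ is quasisimple and $2$-generated, and its center is cyclic and consists of scalars. Its universal cover $\hat G(V)$ is $G(V)$ itself, except in the \emph{spin cases}: sets, and quadratic spaces in odd characteristic. In those cases $\hat G(V)$ is a double cover, and an involution of $G(V)$ having $2a$ transpositions, or a $(-1)$-eigenspace of dimension $2a$, lifts to elements of order $2$ if $a$ is even and of order $4$ if $a$ is odd \cite[Secs.~5.2, 6.1, 6.2]{GLS}.

\subsection{Gluing}
We use the Curtis-Steinberg-Tits presentation in the following form \cite[Theorem~2.9.3]{GLS}: a universal group of Lie type of rank at least $3$ is the amalgamated product of the subgroups generated by pairs of its fundamental rank $1$ subgroups.

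\begin{lemma}\label{glue}
Let $V=W\perp V_1\perp\dots\perp V_m$, where $m\ge2$ and $\dim W\ge 6m+8$.
\begin{itemize}
\item[\rm(i)] The subgroups $G(W\perp V_s)$ generate $G(V)$.
\item[\rm(ii)] Let $\pi\colon L\to G(V)$ be a homomorphism, where $L$ is generated by perfect subgroups $L_s$ such that $\pi(L_s)=G(W\perp V_s)$. If the restriction of $\pi$ to each $\gen{L_s,L_t}$ has central kernel, then so does $\pi$.
\end{itemize}
\end{lemma}

\begin{proof}
First let $V$ be a set. Then (i) is clear. For (ii), fix $\alpha,\alpha'\in W$. If $a\in W\perp V_s$ is a third point, then $(\alpha,\alpha',a)$ has a unique lift $x_a\in L_s$ of order $3$; when $a\in W$ it does not depend on $s$, by uniqueness in $\gen{L_s,L_t}$. These lifts generate $L$. Any two pairs of them in $\gen{L_s,L_t}$ are conjugate there, so all of the elements $(x_ax_{a'})^2$, $a\ne a'$, are equal to a single central element of $L$. Now use \eqref{Carm}.

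In the remaining cases choose pairwise orthogonal nondegenerate subspaces $A_s\le W$ of dimension at most $2$ such that $V_s^+=V_s\perp A_s$ is a sum of hyperbolic planes, and write $W=W^-\perp A_1\perp\dots\perp A_m$. (In the linear case take $A_s=0$, and read ``$1$-space'' for ``hyperbolic plane''.) Then $W^-$ is the sum of an anisotropic space and at least $m+3$ hyperbolic planes $P_0,P_1,\dots$. Order the planes as follows:
\[
P_0,\ \text{those of }V_1^+,\ P_1,\ \text{those of }V_2^+,\ \dots,\ \text{those of }V_m^+,\ P_m,\ P_{m+1},\ \dots.
\]
This determines a system of fundamental rank $1$ subgroups. Each is supported either on two consecutive planes or inside $W^-$, and hence on some $W\perp V_s$. This proves (i).

In (ii) we may assume that $m\ge3$, so that $\dim W^-\ge20$. View $\hat G(U)$ inside $\hat G(V)$ for the summands $U\supseteq W^-$ that occur below. By (i), $\gen{L_s,L_t}$ is a perfect central extension of $G(W\perp V_s\perp V_t)$, so there is a unique homomorphism $f_{st}$ from $\hat G(W\perp V_s\perp V_t)$ onto it that is compatible with $\pi$. By the uniqueness of lifts, the restriction $f_s\colon\hat G(W\perp V_s)\to L_s$ is independent of $t$, and all $f_s$ agree on $\hat G(W)$. Any two fundamental subgroups lie in the domain of a single $f_{st}$. Therefore the images of the fundamental subgroups generate a central extension $L^*\le L$ of $G(V)$.

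It remains to show that $L^*=L$. The fundamental subgroups supported on $P_{s-1}\perp V_s^+\perp P_s$ generate a group of type $A$, which contains the rank $1$ subgroup joining $P_{s-1}$ to $P_s$. Hence $L^*$ contains the images of a fundamental system for $\hat G(W^-)$. It follows that $L^*$ contains the image of $\hat G(W^-\perp V_s^+)$ for every $s$. Repeated use of (i) shows that it contains the image of $\hat G(W)$, and then that of $\hat G(W\perp V_s)$, which is $L_s$.
\end{proof}

\subsection{Choosing primes}

\begin{lemma}\label{primes}
Let $n$ be sufficiently large and let $d\le n$ be an odd positive integer. There are at least two primes $p$ such that $n^{1/10}\le p\le n^{1/5}$ and $pr$ is prime to $6d$, where $r=(p-1)/2$. For each of them there is a prime $c$ not dividing $d$ such that $0.99r<c<r$.
\end{lemma}

\begin{proof}
Let $x=n^{1/5}$. By \cite[Lemma~1]{HB}, there are $\gg x/(\log x)^2$ primes $p\le x$ such that every prime factor of $r$ exceeds $r^{1/4}$. Discard those with $p<x^{1/2}$. For the others, every prime factor of $pr$ exceeds $x^{1/9}$. A prime of that size divides $pr$ for at most $x^{8/9}+1$ values of $p$, and $d$ has $O(\log x)$ prime factors. This proves the first assertion. The second follows from the Prime Number Theorem.
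\end{proof}

\emph{Throughout the rest of the paper, $V$ is a space of sufficiently large dimension $n$, and $Z=\gen\zeta$ is a central subgroup of $G(V)$ of odd order $d$; and $p,r,c$ are as in Lemma~\ref{primes}.} Note that $d\le n$, that $p\equiv11\pmod{12}$, and that $p$ exceeds any given absolute constant.

\section{The first two relations}\label{two}

\subsection{The group $\Gamma$}
Let $j=pr$. Let $\kappa$ be an integer generating the group of squares in $(\Z/p^2)^*$, which has order $j$. Then $\kappa\not\equiv0,\pm1\pmod p$, so there is a positive integer $k$ with $k+1\equiv\kappa k\pmod{p^2}$. Neither $k$ nor $k+1$ is divisible by $p$. In any group with generators $y,w$ we abbreviate
\[
b=w^3,\qquad z=w^j,\qquad z_t=z^{y^t}.
\]
Thus $b$ commutes with $z$, and $b^j=z^3$. Define
\begin{equation}\label{Gamma}
\Gamma=\gen{y,w\mid y^{p^2}=w^{3j}=1,\ y^b=y^\kappa,\ (z_0z_1)^2=1}.
\end{equation}
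In a perfect group, two relations do the work of these four, up to a central element:

\begin{lemma}\label{two relations}
Let $J=\gen{y,w}$ be a perfect group in which
\[
(y^k)^b=y^{k+1}\qquad\text{and}\qquad y^{p^2}=(z_0z_k)^2 .
\]
Then $y^{p^2}=1$, the element $w^{3j}$ is central, and $J/\gen{w^{3j}}$ satisfies \eqref{Gamma}.
\end{lemma}

\begin{proof}
Let $Y=y^{p^2}$, and let $C$ be the centralizer of $Y^{k+1}$. Then $C$ contains $y$ and $z_0z_k$. Since $Y^{k+1}=(Y^k)^b$, it also contains $(z_0z_k)^b=z_0z_{k+1}$. Hence $C$ contains $z_k^{-1}z_{k+1}$ and all of its conjugates $z_t^{-1}z_{t+1}$ under $\gen y$. Therefore it contains $z_0^{-1}z_k$, and so also $z^2$ and $z^6=b^{2j}$.

On the other hand, $b^{2j}$ conjugates $Y^{(k+1)k^{2j}}$ to $Y^{(k+1)^{2j+1}}$. Thus $y$ has finite order. The conjugate elements $y^k$ and $y^{k+1}$ generate the same subgroup of $\gen y$, which must be all of $\gen y$. Consequently $\gen Y=\gen{Y^{k+1}}$ is normalized by $b=w^3$ and centralized by $z^2=w^{2j}$. Since $(3,2j)=1$, it is normal in $J$. A cyclic normal subgroup of a perfect group is central, so $Y^k=(Y^k)^b=Y^{k+1}$ and $Y=1$.

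Now $y^b=y^\kappa$, so that $w^{3j}=b^j$ is central. One of $\pm k$ is a power of $\kappa$ modulo $p^2$, so $z_0z_k$ is conjugate to $z_0z_1$ or to $z_1z_0$.
\end{proof}

In $\Gamma$ the subscript of $z_t$ is read modulo $p^2$, and $z_t^{\,b}=z_{\kappa t}$. Since $-1$ is a nonsquare, $T=\gen{y,b}$ is transitive on the unordered pairs of subscripts whose difference is a unit. Hence
\begin{equation}\label{columns}
z_t^3=1,\qquad (z_tz_u)^2=1\quad\text{whenever }t\not\equiv u\pmod p.
\end{equation}
We call $t\bmod p$ the \emph{column} of $z_t$. For $S\subseteq\F_p$ let $K_S$ be the subgroup generated by all $z_t$ whose column lies in $S$, and let $L=K_{\F_p}\unlhd\Gamma$. The group $T$ permutes the $K_S$ in accordance with its action on $\F_p$, where it is transitive on unordered pairs and the stabilizer of $0$ is $\gen{y^p,b}$. By \eqref{Carm}, three of the $z_t$ from different columns generate a quotient of $A_5$. Hence $K_S$ is perfect when $|S|\ge3$.

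\subsection{Commuting subgroups}

\begin{lemma}\label{slots}
Fix $m\ge1$, and assume that $p$ is large in terms of $m$. Let $S,X\subseteq\F_p$ with $|S|\le4$ and $|X|\le p/50$. Then there are conjugates $H_i=K_S^{g_i}$, $1\le i\le m$, such that
\begin{itemize}
\item[\rm(i)] $[H_i,H_{i'}]=1$ whenever $i\ne i'$; and
\item[\rm(ii)] every $H_i^{\,b}$ centralizes $K_X$ and all of $H_1,\dots,H_m$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $z_u,z_{u'}$ in two distinct columns outside $S$, and let $S^+$ consist of $S$ and these two columns. We claim that $H=K_S^{z_uz_{u'}}\le K_{S^+}$ centralizes every $z_{t'}$ whose column is not in $S^+$. For, if the column of $z_t$ is in $S$, then $z_t,z_u,z_{u'},z_{t'}$ satisfy \eqref{Carm} for $A_6$. In that group $z_uz_{u'}=(\alpha,u')(\alpha',u)$ conjugates $z_t$ to $(u',u,t)$, and this commutes with $z_{t'}=(\alpha,\alpha',t')$.

Now choose $s_1,\dots,s_m\in\F_p$, one after another, so that $X$ and the $2m$ sets $S^++s_i$ and $\kappa(S^++s_i)$ are pairwise disjoint. Since $\kappa\not\equiv0,1\pmod p$, at most $12|X|+O(m)<p$ values are forbidden at each step. The groups $H_i=H^{y^{s_i}}$ behave as required.
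\end{proof}

\section{Mapping $\Gamma$ onto $G(V)$}\label{action}

\begin{proposition}\label{phi}
There are a decomposition $V=W\perp V_0\perp\dots\perp V_{p-1}$, with $\dim W\ge6p+8$, and a homomorphism $\varphi\colon\Gamma\to G(V)$ having the following properties, where $V_S$ denotes the sum of the $V_s$ for $s\in S$.
\begin{itemize}
\item[\rm(i)] $T$ preserves $W$ and permutes the $V_s$ as it does their subscripts.
\item[\rm(ii)] $y^p$ is trivial on $W$, and induces an element of $G(V_s)$ of order $p$ on each $V_s$.
\item[\rm(iii)] $\varphi(K_S)=G(W\perp V_S)$ whenever $|S|\ge2$.
\end{itemize}
In the spin cases we can arrange for the lifts of $\varphi(z_0z_1)$ to $\hat G(V)$ to have order $2$ or order $4$, as we please.
\end{proposition}

The rest of this section contains the proof.

\subsection{The construction}
Let $D=D^-\perp E$ be a space of the same kind as $V$, where both summands have dimension at least $20$; we will specify them shortly. Let $u_1,u_2$ generate $G(D)$. Let $V_0$ be the sum of $2p+1$ copies $D_\iota$ of $D$, indexed by $\iota\in(\F_p\times\{1,2\})\cup\{*\}$. Permutations of the indices act on $V_0$ as isometries. We use the three permutations
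\begin{gather*}
\tau\colon(t,i)\mapsto(t+1,i),\qquad \beta\colon(t,i)\mapsto(\kappa t,i)\qquad\text{(both fixing $*$)},\\
\gamma_0=\big((0,2),(1,1),(2,1),\dots,(p-1,1)\big)\,\big(*,(1,2),(2,2),\dots,(p-1,2)\big).
\end{gather*}
Let $h$ act as $u_i$ on $D_{(t,i)}$ when $t$ is a nonsquare, and trivially on the other summands. Set $\gamma=\gamma_0^h$. Since $h$ commutes with $\beta$,
\[
\tau^p=\gamma^p=\beta^r=1,\qquad \tau^\beta=\tau^\kappa,\qquad\gamma^\beta=\gamma^\kappa .
\]
Let $E_0$ be the copy of $E$ in $D_*$, and let $E_t=E_0\gamma^t$, so that $E_t\le D_{(t,2)}$ for $t\ne0$. Write
\[
V_0=B\perp E_0,\qquad B=C\perp E_1\perp\dots\perp E_{p-1}.
\]
Then $B$ is invariant under $\tau$ and $\beta$, while $C$ is invariant under $\gamma$.

Consider the semidirect product $\gen y\rtimes\gen b$ of order $p^2j$ in which $y^b=y^\kappa$. Its subgroup $\gen{y^p,b}$ acts on $V_0$ by $y^p\mapsto\gamma$, $b\mapsto\beta$. Inducing, we obtain an action of $\gen{y,b}$ on $V_0\perp\dots\perp V_{p-1}$, where $V_s=V_0y^s$. Let $W=B'\perp B''$ be the sum of two more copies of $B$, on each of which $y$ acts as $\tau$ and $b$ acts as $\beta$. Primes will indicate summands of $B'$ and $B''$. Finally, let $z$ be the isometry of order $3$ that cycles $B'\to B''\to B\to B'$ by the natural identifications and is trivial on the complement.

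Then $z$ commutes with $b$, so there is a unique element $w$ of $\gen{b,z}$ with $w^3=b$ and $w^j=z$. The conjugate $z_t$ cycles $B'\to B''\to By^t\to B'$, and the map $B'\to B''$ does not depend on $t$. Hence $z_0z_1$ is an involution, interchanging two pairs of copies of $B$. We have defined an action $\varphi$ of $\Gamma$ satisfying (i) and (ii). The elements $y,b,z$ have odd order. In the linear and unitary cases they also have determinant $1$, since $\tau,\beta,\gamma$ do and all summands are permuted in cycles of odd length.

The space we have built has dimension $N\dim D-2\dim E$, where $N=(p+2)(2p+1)$. Since $N$ is odd, we can choose $\dim E$ \emph{of either parity} so that $20\le\dim E<20+2N$ and $N$ divides $n+2\dim E$. Let $\dim D=(n+2\dim E)/N$. Then $\dim D\equiv n\pmod2$, and $\dim D\ge\dim E+20$ since $n\ge p^5$. In the symplectic case, and the quadratic case in characteristic $2$, we take $\dim E$ even. In the quadratic case the discriminant or Arf invariant of our space is that of $D$, and we choose it to be that of $V$. Thus our space can be identified with $V$, and $\varphi(\Gamma)\le G(V)$. Clearly $\dim W\ge6p+8$.

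In the spin cases the parity of $\dim B\equiv n+\dim E\pmod 2$ is at our disposal. This proves the last assertion of the proposition.

\subsection{Generation}
It remains to prove (iii). We omit $\varphi$ from the notation, and write $K=K_{\{0,1\}}$. The main task is to show that $K\ge G(W)$.

\smallskip
\emph{One column.} Identify each of the $3p-2$ \emph{blocks} $E_t',E_t''$ ($t\ne0$) and $E_t$ ($t\in\F_p$) with $E$ by means of $\gamma^t$. Then $z_{pi}$ permutes the blocks, respecting these identifications, as
\[
\prod_{t\ne0}(E_t',E_t'',E_{t+i}).
\]
Hence $K_{\{0\}}$ is transitive on the blocks, and $z_0^{-1}z_p$ induces the cycle
\[
(E_1,E_2,\dots,E_{p-1},E_0,E'_{p-1},E'_{p-2},\dots,E_1').
\]
Its length $2p-1$ is prime to $3p-2$ and more than half of it, so the action is primitive. A primitive group containing a cycle with at least $3$ fixed points contains the alternating group \cite[Corollary~1.3]{Jo}. Thus $K_{\{0\}}$ induces $A_{3p-2}$ on the blocks. On $C'\perp C''\perp C$ it induces a subgroup of the solvable group $\gen\gamma\wr C_3$. Consequently $K_{\{0\}}$ contains the group $\Pi$ of all even permutations of the blocks, acting trivially on their complement.

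The element $z_p^{-1}z_0$ acts as $\gamma$ on $C'$. Multiplying it by a member of $\Pi$, we obtain $g\in K_{\{0\}}$ that acts as $\gamma$ on $C'$ and as $(E_1',\dots,E_{p-1}')(E_1'',E_2'')$ on the blocks. Then $g$ preserves $B'$, and it agrees with $\gamma$ on $D'_\iota$ whenever neither $\iota$ nor $\iota\gamma_0$ is $*$. The subgroup $Q=\gen{g,g^y}$ of $K$ preserves $B'$ and is trivial on every $E_t$, since $g^y$ is trivial on $V_0$.

\smallskip
\emph{Two columns.} We claim that $Q$ carries $D'_{(1,2)}$ to every $D'_\iota$ with $\iota\ne*$, and that its stabilizer induces a group containing $G(D)$ on $D'_{(1,2)}$.

For fixed $i$, powers of $g$ connect all of the $D'_{(t,i)}$ with $t\ne0$, and do so by the identity map of $D$ if both values of $t$ are squares. Since $p\equiv11\pmod{12}$, the number $3$ is a square. Hence $g^3$ carries $D'_{(0,2)}$ to $D'_{(3,1)}$ by the identity, and so $(g^y)^3$ carries $D'_{(1,2)}$ to $D'_{(4,1)}$ by the identity. Also, $g^y$ carries $D'_{(p-1,1)}$ to $D'_{(0,1)}$. This proves the first part of the claim, and shows that all $D'_{(t,i)}$ with $t$ a nonzero square are connected by identity maps.

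Let $\nu$ be the least integer greater than $4$ that is a nonsquare modulo $p$. Then $\nu-2$ and $\nu-1$ are nonzero squares. Therefore $g$ carries $D'_{(\nu-1,i)}$ to $D'_{(\nu,i)}$ by $u_i$, whereas $g^y$ does so by the identity. So $g(g^y)^{-1}$ induces $u_i$ on $D'_{(\nu-1,i)}$ for $i=1,2$, and the claim follows.

\smallskip
\emph{Completion of the proof.} Given $u\in G(E)$, choose $a\in Q$ acting as $1\perp u$ on $D'_{(1,2)}=D^-\perp E_1'$. If $\sigma=(E_1',E_0,E_1)\in\Pi$, then $\sigma^{-1}\sigma^a$ acts as $u$ on one block and as $u^{-1}$ on another, and is trivial on their complement. Conjugating by $\Pi$ and taking commutators, we find that $K\ge G(E_1')$. Since $G(D)$ is quasisimple, the claim now gives $K\ge G(D^-\perp E_1')$. Conjugation by $\Pi$ gives $K\ge G(D^-\perp E_0)$, and then $K\ge G(D'_{(1,2)}\perp E_0)$ by Lemma~\ref{glue}(i).

Conjugating by $Q$, we obtain $G(D'_\iota\perp E_0)$ for every $\iota\ne*$. The only other summand of $B'$ is the copy of $D^-$ with index $*$, and it lies in $D'_{(p-1,2)}g$. Repeated use of Lemma~\ref{glue}(i) yields $K\ge G(B'\perp E_0)$. Conjugation by $z$ yields $K\ge G(B''\perp E_0)$, and hence $K\ge G(W)$.

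By the transitivity of $T$ on pairs, $K_S\ge G(W)$ whenever $|S|\ge2$. If the column $s$ of $z_t$ is in $S$, then $K_S$ contains $G(W)^{z_t}=G(B''\perp By^t)$, and so contains $G(W\perp By^t)$. Here $By^t$ and $By^{t+p}$ are the complements in $V_s$ of $E_0y^t$ and $E_1y^t$. By Lemma~\ref{glue}(i), $K_S$ contains $G(W\perp V_s)$ for each $s\in S$, and hence contains $G(W\perp V_S)$. The reverse inclusion is clear. This proves Proposition~\ref{phi}.\qed

\section{Relators in four columns}\label{local}

From now on let $S=\{0,1,2,\kappa\}\subseteq\F_p$.

\begin{proposition}\label{rho}
There are elements $\rho_1,\dots,\rho_m\in K_S\cap[\ker\varphi,\Gamma]$, where $m$ is an absolute constant, with the following property. Let $\Delta$ be the quotient of $\Gamma$ by the normal closure of all $[\rho_i,K_S]$. Then $\varphi$ makes the image $\bar L$ of $L$ in $\Delta$ a perfect central extension of $G(V)$.
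\end{proposition}

\begin{proof}
The element $y^p$ normalizes $K_S$, and $K^+=K_S\gen{y^p}$ is generated by at most $5$ elements. By Proposition~\ref{phi}(ii,\,iii), $\varphi(K^+)\cong G(W\perp V_S)\times C_p$, and the kernel $N_0$ of $\varphi$ on $K^+$ lies in $K_S$. By \cite[Theorem~A and Sec.~6.6]{GKKL1}, every quasisimple alternating or classical group has a presentation with an absolutely bounded number of generators and relations. Hence so does $\varphi(K^+)$, and by \cite[Lemma~2.1]{GKKL1} it has one on the given generators. Thus $N_0$ is the normal closure in $K^+$ of a bounded number of elements. Let $\rho_1,\dots,\rho_m$ be the commutators of these elements with the generators of $K^+$. Their normal closure in $K^+$ is $[N_0,K^+]$.

We now work in $\Delta$, through which $\varphi$ factors. There $[N_0,K^+]$ centralizes the perfect group $K_S$, and hence so does $N_0$. Therefore $K_S$ is a central extension of $G(W\perp V_S)$.

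For $s\in S$ let $L_s$ be the unique perfect subgroup of $K_S$ mapping onto $G(W\perp V_s)$. By Proposition~\ref{phi}(iii), it lies in $K_{\{s,t\}}$ for every $t\in S\setminus\{s\}$. The elements $y^p$, $b$ and $y$ conjugate $K_{\{0,1\}}$ to the subgroups $K_{\{0,1\}}$, $K_{\{0,\kappa\}}$ and $K_{\{1,2\}}$ of $K_S$. By uniqueness,
\[
L_0^{y^p}=L_0^b=L_0,\qquad L_0^y=L_1,\qquad L_1^y=L_2,\qquad L_1^b=L_\kappa .
\]
We may therefore define $L_s=L_0^{y^s}$ for all $s\in\F_p$, and $T$ permutes these groups as it does their subscripts. Those with $s\in S$ generate $K_S$ modulo its center by Lemma~\ref{glue}(i), and hence generate $K_S$. So the $L_s$, $s\in\F_p$, generate $\bar L$. Each pair of them is conjugate under $T$ to the pair $L_0,L_1$ inside $K_S$. Now apply Lemma~\ref{glue}(ii).
\end{proof}

\section{Theorem A}\label{proofA}

We first construct the element $v$ in \eqref{shape}. Let $a=r-c$, and let
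\[
X=\{0\}\cup\{\pm\kappa^i\mid0\le i\le a\}\subseteq\F_p,
\]
so that $3\le|X|\le p/50$. The isometry $\varphi(b)$ permutes the $V_s$, $s\ne0$, in two cycles of length $r$. We shorten these to cycles of length $c$: define an isometry $x$ of $V$ by
\[
x=\begin{cases}
\zeta&\text{on $W\perp V_0$, and on $V_{\pm\kappa^i}$ for $0\le i<a$},\\
\varphi(b)&\text{on $V_{\pm\kappa^i}$ for $a\le i\le r-2$},\\
\zeta^c\varphi(b)^{1-c}&\text{on $V_{\pm\kappa^{r-1}}$}.
\end{cases}
\]
Then $\zeta^{-1}x$ has order $c$, and acts as two $c$-cycles of summands. Hence $x\in G(V)$ and $x^c=\zeta^c$. Moreover, $\varphi(b)^{-1}x$ preserves $W\perp V_X$ and is trivial on the other $V_s$. By Proposition~\ref{phi}(iii), there is an element $v\in K_X$ such that
\begin{equation}\label{bv}
\varphi(bv)^c=\zeta^c .
\end{equation}

Take the $\rho_i$ from Proposition~\ref{rho} and the $g_i$ from Lemma~\ref{slots}, and let
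\[
P=\rho_1^{g_1}\rho_2^{g_2}\cdots\rho_m^{g_m}.
\]
Both $v$ and $P$ lie in the derived group of $\Gamma$. Represent them by words having exponent sum $0$ in each of $y$ and $w$. Let $J$ be the group with the following presentation.

\smallskip
\noindent{\bf Generators:} $y$, $w$.

\smallskip
\noindent{\bf Relations:}
\begin{enumerate}
\item $(y^k)^b=y^{k+1}$.
\item $y^{p^2}=(z_0z_k)^2$.
\item $(bv)^c=P$.
\end{enumerate}

\begin{lemma}\label{central}
$J$ is a perfect central extension of $G(V)/Z$, by way of $\varphi$.
\end{lemma}

\begin{proof}
By \eqref{bv}, $\varphi$ induces a surjection $J\to G(V)/Z$. In the abelianization of $J$ our relations give $y=1$, $w^{4j}=1$ and $w^{3c}=1$. Since $(4j,3c)=1$, the group $J$ is perfect. By Lemma~\ref{two relations}, $w^{3j}$ is central and $\bar J=J/\gen{w^{3j}}$ is a quotient of $\Gamma$. We calculate in $\bar J$.

By (3), $P$ commutes with $bv$. By Lemma~\ref{slots}(ii), $P^b$ commutes with $v$. Hence
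\[
P=P^{bv}=P^b,
\]
and a second use of Lemma~\ref{slots}(ii) shows that $P$ centralizes every $H_i$. By Lemma~\ref{slots}(i), so do all of the factors of $P$ other than $\rho_i^{g_i}$. Therefore $\rho_i^{g_i}$ centralizes $H_i=K_S^{g_i}$. Thus each $\rho_i$ centralizes $K_S$, and $\bar J$ is a quotient of $\Delta$.

Modulo the image of $L$ we have $z=v=P=1$, and so $b^c=b^j=1$. Then $w=1$, and $y=1$ by (1). Hence $\bar J$ is the image of $\bar L$, and the lemma follows from Proposition~\ref{rho}.
\end{proof}

It remains to identify this central extension.

\smallskip
\noindent{\bf Case 1: not a spin case.} Here $G(V)$ is its own universal cover, so that $J=G(V)/Z_1$ with $Z_1\le Z$. The generators of $J$ are $\varphi(y)\epsilon$ and $\varphi(w)\delta$ for some $\epsilon,\delta\in Z/Z_1$. Relation (1) gives $\epsilon=1$. Relation (2) then gives $\delta^{4j}=1$, so $\delta=1$ because $(4j,d)=1$. Finally, (3) and \eqref{bv} give $\zeta^c\in Z_1$. Since $(c,d)=1$, we have $J\cong G(V)/Z$.

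\smallskip
\noindent{\bf Case 2: a spin case.} Here $Z=1$, and $J$ is either $G(V)$ or $\hat G(V)$.

First choose $\varphi$ so that the lifts of $\varphi(z_0z_1)$ have order $4$. The same is then true of the conjugate element $\varphi(z_0z_k)$. In $J$ we have $(z_0z_k)^2=y^{p^2}=1$ by Lemma~\ref{two relations}. Hence $J\cong G(V)$.

Next choose $\varphi$ so that these lifts have order $2$. Then the lifts $\hat y,\hat w\in\hat G(V)$ of odd order of $\varphi(y),\varphi(w)$ satisfy \eqref{Gamma}, and hence satisfy (1) and (2). They satisfy (3) modulo the kernel of $\hat G(V)\to G(V)$. The exponent sum of $w$ is even in (1) and (2), and odd in (3). Therefore, after multiplying $\hat w$ by the involution in that kernel if necessary, we have generators of $\hat G(V)$ satisfying all three relations. Hence $J\cong\hat G(V)$.

\smallskip
This proves (b) and (c) of Theorem~A. For (a), take the presentation of $G(V)$ and add one relation to kill its cyclic center.\qed

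\smallskip
Corollary~A$'$ follows, since the multiplier of each group listed there is nontrivial, and that of ${\rm P}\Omega^+(n,q)$ is not cyclic.

\section{Theorem B and Corollary B$'$}\label{proofB}

\noindent\emph{Proof of} Theorem~B.
Let $G=\hat G(V)$, so that $H^2(G,\F_\ell)=0$ for every prime $\ell$. By Lubotzky's formula for the number of profinite relations (\cite{Lu}; see \cite[Sec.~7]{GKKL1}), $G$ has a profinite presentation with $2$ generators and $2$ relations provided that
\begin{equation}\label{goal}
\dim H^2(G,M)-\dim H^1(G,M)\le\dim M
\end{equation}
for every nontrivial irreducible $\F_\ell G$-module $M$ and every $\ell$.

Fix such a module, and let $e=\dim M$. Take $Z=1$, and use Lemma~\ref{primes} to choose $p\ne\ell$. As in Case~2 above, we can choose $\varphi$ so that it lifts to a surjection $\hat\varphi\colon\Gamma\to G$. Let $F$ be the free group on $y,w$, and let $R$ be the kernel of $F\to\Gamma\to G$. Let $\mathcal H$ be the space of homomorphisms $f\colon R\to M$ such that $f(u^g)=f(u)g$ for all $u\in R$ and $g\in F$. There is an exact sequence
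\[
0\to H^1(G,M)\to H^1(F,M)\to\mathcal H\to H^2(G,M)\to0,
\]
and $\dim H^1(F,M)=e$. Hence \eqref{goal} says that $\dim\mathcal H\le2e$. We cut $\mathcal H$ down to $0$ in three steps.

\smallskip
\emph{Step 1: the metacyclic relations.} Let $r_1=y^{-(k+1)}(y^k)^b$, and let $\mathcal H_1$ consist of those $f\in\mathcal H$ that vanish on $y^{p^2}$ and $r_1$. For any $f\in\mathcal H$, the vector $f(y^{p^2})$ lies in the fixed space $M^y$. If it is $0$, then the identity $(y^{k+1}r_1)^{p^2}=(y^{kp^2})^b$ shows that $f(r_1)$ is killed by $\sum_{i=0}^{p^2-1}y^i$. Since $\ell\ne p$, it then lies in the complement $[M,y]$ of $M^y$. Thus
\[
\dim\mathcal H/\mathcal H_1\le e.
\]
The element $w^{3j}$ is central in $F$ modulo the normal closure of $y^{p^2}$ and $r_1$. So if $f\in\mathcal H_1$ then $f(w^{3j})\in M^G=0$. Hence $f$ is defined on the kernel of $\Lambda\to G$, where
\[
\Lambda=\gen{y,w\mid y^{p^2}=w^{3j}=1,\ y^b=y^\kappa}.
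\]

\smallskip
\emph{Step 2: Carmichael's relation.} Write $r_{s,t}=(z_sz_t)^2\in\Lambda$. Let $U=\{f(r_{0,1})\mid f\in\mathcal H_1\}$, and let $\mathcal H_2$ consist of those $f\in\mathcal H_1$ that vanish on $r_{0,1}$. We claim that
\begin{equation}\label{saving}
\dim\mathcal H_1/\mathcal H_2=\dim U\le e-e/36.
\end{equation}
Let $\lambda$ be the rank of $z-1$ on $M$. We give two estimates for the codimension of $U$, one useful when $\lambda$ is large and the other when it is small.

First, $z_0z_1$ fixes $U$ pointwise. In $A_5$ a $3$-cycle is a product of two involutions, so in $G$ the element $z$ is a product of two conjugates of $z_0z_1$. Hence $U$ has codimension at least $\lambda/2$.

For the second estimate choose six subscripts in distinct columns, among them $0,1,\kappa,\kappa+1$. Let $\Phi$ be the free product of the corresponding six groups $\gen{z_t}$ of order $3$, and let $\Phi_0$ be the kernel of the map $\Phi\to A_8$ given by \eqref{Carm}. The natural map $\Phi\to\Lambda$ sends $\Phi_0$ into the domain of $f$. Since $H_2(\Phi)=0$ and $H_2(A_8)=C_2$, we have $\Phi_0/[\Phi_0,\Phi]\cong C_2\times C_3^6$, where the second factor maps isomorphically onto $\Phi/[\Phi,\Phi]$. By symmetry all $r_{s,t}$ have the same component in $C_2$. It follows that
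\[
r_{0,1}\,r_{\kappa,\kappa+1}\equiv r_{0,\kappa}\,r_{1,\kappa+1}\pmod{[\Phi_0,\Phi]}.
\]
In $\Lambda$ these four elements are the conjugates of $r_{0,1}$ by $1$, $y^\kappa$, $b$ and $by$. Applying $f$, we find that
\[
U\theta\subseteq[M,\Phi],\qquad\text{where }\theta=1+y^\kappa-b-by;
\]
and $\dim[M,\Phi]\le6\lambda$. In order to bound the rank of $\theta$ we use the identity
\[
(1+y)\theta=(1-b)(1+y)(1+y^\kappa).
\]
Since $y$ and $z$ generate $G$, we have $M^y\cap M^z=0$, and so $\dim M^y\le\lambda$. The kernels of $1+y$ and $1+y^\kappa$ lie in $M^y$, because $y$ has odd order. Also, $y\in\gen{b,b^y}$, so that $1-b$ has rank at least $(e-\lambda)/2$. Therefore $\theta$ has rank at least $(e-\lambda)/2-2\lambda$, and $U$ has codimension at least $(e-17\lambda)/2$.

One of the numbers $\lambda/2$ and $(e-17\lambda)/2$ is at least $e/36$. This proves \eqref{saving}.

\smallskip
\emph{Step 3: the remaining relators.} Each $f\in\mathcal H_2$ is defined on $\ker\hat\varphi\le\Gamma$. This kernel contains the elements $\rho_i$ of Proposition~\ref{rho}, since $\hat\varphi(\ker\varphi)$ is central. Apply Lemma~\ref{slots} with $36m$ in place of $m$, obtaining pairwise commuting groups $H_t=K_S^{g_t}$ for $1\le t\le36m$.

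Fix $i$, and let $U_i$ be a complement to the $K_S$-fixed vectors in the space $\{f(\rho_i)\mid f\in\mathcal H_2\}$. If $t'\ne t$ then $H_{t'}$ centralizes $\rho_i^{g_t}$, and so fixes $U_ig_t$ pointwise. Hence, if $\sum_t v_tg_t=0$ with $v_t\in U_i$, then each $v_tg_t$ is fixed by $H_t$, so that $v_t=0$. The $36m$ subspaces $U_ig_t$ are therefore independent, and $\dim U_i\le e/(36m)$. Consequently, if $\mathcal H_3$ consists of those $f\in\mathcal H_2$ for which all $f(\rho_i)$ are fixed by $K_S$, then
\[
\dim\mathcal H_2/\mathcal H_3\le e/36.
\]

Each $f\in\mathcal H_3$ vanishes on all $[\rho_i,K_S]$, and so is defined on the kernel $\Delta_0$ of $\Delta\to G$. By Proposition~\ref{rho}, $[\Delta_0,\bar L]\le\Delta_0\cap\bar L\le Z(\bar L)$. Since $\bar L$ is perfect, it centralizes $\Delta_0$. As $\bar L$ maps onto $G$, we obtain $f(\Delta_0)\subseteq M^G=0$. Thus $\mathcal H_3=0$, and
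\[
\dim\mathcal H\le e+(e-e/36)+e/36=2e.
\]

This proves the first assertion of the theorem. A quasisimple group is the quotient of its universal cover by its multiplier, which can be killed using one more relation for each of its generators. Schur's bound also holds for profinite presentations \cite{Lu}, and this completes the proof.\qed

\medskip
\noindent\emph{Proof of} Corollary~B$'$.
By the long exact sequence we may assume that $M$ is irreducible. If it is trivial, then $\dim H^2(G,M)\le d(M(G))\le2$. Otherwise, let $\hat G$ be the universal cover of $G$. Inflation embeds $H^2(G,M)$ into $H^2(\hat G,M)$, since $\Hom(M(G),M^G)=0$. By \cite{GH}, $\dim H^1(\hat G,M)\le\frac12\dim M$. Now \eqref{goal} gives $\dim H^2(G,M)\le\frac32\dim M$.\qed

\section{Concluding remarks}

\noindent 1. For a universal cover $G$ of large rank, Theorems~A and~B leave two possibilities. Either Wilson's conjecture holds for $G$, or $G$ needs exactly one more relation as an abstract group than as a profinite group. In particular, in large rank the conjecture cannot be refuted by calculating first and second cohomology groups of finite modules.

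\medskip
\noindent 2. The restriction to odd $|Z|$ in Theorem~A(c) comes from relation (2), whose exponent sum in $w$ is even. For the simple groups with cyclic multiplier that are not covered by Theorem~A(c), such as ${\rm PSp}(n,q)$ with $q$ odd, we do not know whether the least number of relations is $3$ or $4$.

\medskip
\noindent 3. Large rank is essential to our method, which needs room for many commuting subgroups. Nothing here applies to groups of bounded rank, and we have not estimated $n_0$. Nor do we control the lengths of $v$ and $P$. It is natural to ask whether $4$ relations can be combined with the length $O(\log n+\log q)$ achieved in \cite{GKKL1}.

\end{document}
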